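\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\R{\mathbf{R}}
\newcommand\E{\mathbf{E}}
\newcommand\F{\mathbf{F}}
\newcommand\A{\mathbf{A}}
\newcommand\B{\mathbf{B}}
\newcommand\G{\mathbf{G}}
\newcommand\D{\mathcal{D}}
\newcommand\Nm{\mathrm{N}}
\renewcommand\P{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Green-Tao theorem with bounded gaps in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every finite field $\F_q$ and every $k$, there is a $k$-dimensional subspace of $\F_q[t]$ with infinitely many cosets made up entirely of monic irreducible polynomials. Over a prime field the subspace is explicit.
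\end{abstract}

\maketitle

\section{Introduction}

Green and Tao \cite{gt} proved that there are arithmetic progressions of primes of every length, and suggested an analog for polynomials over a finite field. It was established by L\^e \cite{le}:

\begin{theorem}[L\^e]
For every $q$ and $k$, some affine subspace of $\F_q[t]$ of dimension $k$ consists of monic irreducible polynomials.
\end{theorem}

L\^e's subspaces have the form $\{f+Pg:\deg P<k\}$. There are infinitely many of them, but $g$ is allowed to grow with $f$, as is the common difference in \cite{gt}.

The prime tuples conjecture predicts that the difference can be kept fixed. For progressions of two primes this is Zhang's theorem on bounded gaps \cite{zhang}. For three primes it is open. The narrowest known progressions have polylogarithmic differences \cite{tz2}, \cite{shao}. The Maynard-Tao sieve \cite{maynard} finds many primes in bounded intervals, but too few to force a progression, as Tao and Ziegler point out in \cite{tz2}. In function fields the prediction reads as follows.

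\begin{conjecture}\label{conj}
For every $q$, the monic irreducible polynomials in $\F_q[t]$ contain infinitely many translates of one subspace, whose dimension may be as large as we please.
\end{conjecture}

Several results on fixed patterns in $\F_q[t]$ are known. Hall \cite{hall} and Pollack \cite{pollack} used substitutions $t\mapsto t^n$ to treat constant shifts, when $q$ is large in terms of the number of shifts. Sawin and Shusterman \cite{ss} proved the Hardy-Littlewood formula for pairs when $q>685090p^2$ is a power of an odd prime $p$, and Gou, Wang and Xu \cite{gwx} did so for all odd $q>10^{200}$. Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{chlpt} adapted the Maynard-Tao sieve to every $\F_q[t]$. Parshall \cite{parshall} combined their work with L\^e's to find configurations at bounded distance from each other, with $g$ still unbounded. None of these results gives Conjecture \ref{conj} even in dimension $1$ when $q\ge3$, or in dimension $2$ when $q=2$.

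We prove the conjecture in full.

\begin{theorem}[Green-Tao with bounded gaps for function fields]\label{main}
Let $\F_q$ be any finite field and let $k\ge1$. There is an $\F_q$-subspace $U\subset\F_q[t]$ of dimension $k$ such that, for infinitely many $f\in\F_q[t]$, all $q^k$ polynomials in $f+U$ are monic and irreducible.
\end{theorem}

Over a prime field we can write $U$ down. For $a=\sum a_jT^j\in\F_p[T]$ put $a^\flat=\sum a_jt^{(p^j-1)/(p-1)}$.

\begin{theorem}[Explicit subspaces over prime fields]\label{explicit}
Let $\pi_1,\dots,\pi_k\in\F_p[T]$ be distinct monic irreducible polynomials of degree at least $2$. Let $h=\pi_1\cdots\pi_k$ and $H=h^\flat$, and let $V$ be the span of the polynomials $T\pi_i'h/\pi_i$. Then
$$U=\{(u^\flat)^p-H^{p-1}u^\flat:u\in V\}$$
is a subspace of $\F_p[t]$ of dimension $k$. For every sufficiently large prime $m$ there is a monic $a\in\F_p[T]$ of degree $m$ such that every element of
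$$(a^\flat)^p-H^{p-1}a^\flat+H^p+U$$
is monic and irreducible.
\end{theorem}

For instance, $p=2$ and $h=T^2+T+1$ give $U=\{0,t^4+t\}$.

We look for $f$ among very sparse polynomials, whose irreducibility is governed by that of a much smaller polynomial, the reduced norm of an element of a noncommutative ring. The sparse polynomial depends linearly on this element, but the reduced norm does not. In one family, all the elements of a coset of $U$ have the \emph{same} reduced norm, and Dirichlet's theorem is enough. In another, their reduced norms form a polynomial pattern with a long free variable, which is within reach of the transference method of \cite{gt}, \cite{le}, \cite{tz1}, \cite{tz2}. The first family settles prime fields and the second settles all other fields.

\begin{remarks}
The cosets we find are far fewer than the Hardy-Littlewood conjecture predicts. Our subspaces also have a special shape: for $k\ge2$ we do not obtain $\{Pg:\deg P<k\}$ with $g$ fixed.
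\end{remarks}

\section{Outline of the proof and notation}

\subsection{Notation}
Fix a prime $p$ and an integer $e\ge2$. We take $e=p$ for Theorem \ref{explicit}, and $p^e=q$ otherwise. Put $\A=\F_p[T]$ and $\B=\F_{p^e}[T]$, and let $\A_j,\B_j$ be the subgroups of polynomials of degree less than $j$. Let $\sigma$ act on $\B$ by raising coefficients to the $p$-th power, and let $\Nm(x)=\prod_{i=0}^{e-1}\sigma^ix$ be the norm from $\B$ to $\A$. A basis of $\F_{p^e}$ over $\F_p$ identifies $\B$ with $\A^e$ and $\B_j$ with $\A_j^e$. A polynomial in a variable $x\in\B$ will mean a polynomial over $\A$ in the $e$ coordinates of $x$; an example is $\Nm(x)$. The letter $\pi$ denotes a monic irreducible element of $\A$, and $|a|=p^{\deg a}$.

Let $D=\F_{p^e}\{\tau\}$ be the ring of operators $\alpha=\sum\alpha_j\tau^j$ with $\alpha_j\in\F_{p^e}$, where $\tau Y=Y^p$. Thus $\tau\xi=\xi^p\tau$ for scalars $\xi$, and $\tau^e$ is central. We write $\ker\alpha$ for the kernel of $\alpha$ on $\overline{\F}_p$, and put
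$$\alpha^\flat=\sum\alpha_jt^{(p^j-1)/(p-1)},\qquad\text{so that}\quad\alpha Y=Y\,\alpha^\flat(Y^{p-1}).$$
The map $\alpha\mapsto\alpha^\flat$ is $\F_{p^e}$-linear and injective. Call a monic irreducible $F\in\A$ of degree at least $2$ a \emph{Singer polynomial} if $T$ generates the group $(\A/F)^\times/\F_p^\times$.

The analytic arguments involve two large integers $w$ and $m$, with $m$ large in terms of $w$. Put
$$W=\prod_{\deg\pi\le w}\pi,\qquad\G=\A_{m-\deg W},\qquad\lambda=\Big\lfloor\frac m{4e}\Big\rfloor,\qquad\eta=\Big\lfloor\frac m{\sqrt{\log m}}\Big\rfloor.$$
Let $\Phi(W)$ be the number of reduced residue classes modulo $W$. We write $o(1)$ for a quantity $X$ with $\lim_{w\to\infty}\limsup_{m\to\infty}|X|=0$. Implied constants are independent of $w$ and $m$ unless indicated. In the end $w$ will be fixed. A nonzero $c\in\A$ is \emph{smooth} if all its irreducible factors divide $W$; smooth polynomials may depend on $w$ but not on $m$. The symbol $\E$ denotes an average, and $n$ always ranges over $\G$.

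\subsection{Outline of the proof}
Both constructions use the following criterion.

\begin{theorem}[Irreducibility criterion]\label{lift}
Let $\alpha\in D$ be monic of degree $m$ in $\tau$, with $\alpha_0\ne0$. Suppose that $F(\tau^e)$ annihilates $\ker\alpha$ for some Singer polynomial $F$ of degree $m$. Then $\alpha^\flat$ is irreducible over $\F_{p^e}$.
\end{theorem}

For $\alpha=y(\tau^e)+z(\tau^e)\tau$ with $y,z\in\B$, Lemma \ref{norm} below shows that $\ker\alpha$ is annihilated by $F(\tau^e)$ with
\begin{equation}\label{nrd}
F=\Nm(y)+(-1)^{e-1}T\,\Nm(z).
\end{equation}
Changing $z$ by a bounded amount changes $\alpha^\flat$ by a bounded amount, whereas $F$ moves by an amount that depends on $z$. We therefore need the following pattern.

\begin{theorem}[Norm configurations]\label{config}
Given $k\ge1$ and $\delta>0$, there is a finite set $S\subset\A\setminus\{0\}$ with the following property. If $m$ is sufficiently large and $\P\subset\A$ is a set of at least $\delta p^m/m$ monic irreducible polynomials of degree $m$, then there are $g\in S$, $P\in\P$ and $x\in\B_\lambda$ such that
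$$P+(-1)^{e-1}T\,\Nm(g(x+v))\in\P\qquad\text{for all }v\in\B_k.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} using Theorems \ref{explicit}, \ref{lift} and \ref{config}]
By Theorem \ref{explicit} we may assume $q=p^e$ with $e\ge2$. Let $m=e\ell$ with $\ell$ a large prime. By Lemma \ref{singer} below, there are $\gg p^m/m$ Singer polynomials of degree $m$. Apply Theorem \ref{config} to this set. Since $S$ is finite, the same $g$ occurs for infinitely many $\ell$.

As $e$ divides $m$, the polynomial $P$ splits over $\F_q$ into $e$ conjugate factors. So $P=\Nm(y)$ with $y\in\B$ monic of degree $\ell$ and $y(0)\ne0$. For $v\in\B_k$ let
$$\alpha_v=y(\tau^e)+(gx+gv)(\tau^e)\,\tau.$$
This is monic of degree $m$, because $e(\lambda+\deg g)+1<m$. By \eqref{nrd} and Theorem \ref{lift}, every $\alpha_v^\flat$ is irreducible. These polynomials are monic of degree $(p^m-1)/(p-1)$, and they form a coset of
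$$U=\{((gv)(\tau^e)\,\tau)^\flat:v\in\B_k\}.$$
This is an $\F_q$-subspace of dimension $k$ which does not depend on $\ell$.
\end{proof}

Theorem \ref{config} comes from a transference principle and a sieve. For smooth $c$ and $\phi:\G\to\R$, let
$$\Lambda_c(\phi)=\E_{n}\,\E_{x\in\B_\lambda}\ \phi(n)\prod_{v\in\B_k}\phi(n+c\,\Nm(x+v)).$$
The notion of a $J$-pseudorandom measure is defined in Section \ref{S6}.

\begin{theorem}[Relative Szemer\'edi for norm configurations]\label{transfer}
There is $J=J(p,e,k)$ with the following property. For every $\delta>0$ there are $M\ge1$ and $\gamma>0$ such that, if $\nu$ is $J$-pseudorandom, $0\le\phi\le\nu$, $\E\phi\ge\delta$ and $c$ is smooth, then
$$\sum_{0\ne s\in\A_M}\Lambda_{cs^e}(\phi)\ge\gamma-o(1).$$
\end{theorem}

\begin{theorem}[Goldston-Y{\i}ld{\i}r{\i}m majorant]\label{gy}
For every $J$ there is $\kappa>0$ with the following property. For every monic $b\in\A$ of degree $m$ coprime to $W$ there is a measure $\nu$ on $\G$, $J$-pseudorandom uniformly in $b$, such that $\nu(n)=\kappa m\Phi(W)/|W|$ whenever $b+Wn$ is irreducible.
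\end{theorem}

\begin{proof}[Proof of Theorem \ref{config} using Theorems \ref{transfer} and \ref{gy}]
By the pigeonhole principle, some set $b+W\G$, with $b$ as in Theorem \ref{gy}, contains at least $\delta p^m/(m\Phi(W))$ elements of $\P$. Put $\phi(n)=\nu(n)1_\P(b+Wn)$. Since $|\G|=p^m/|W|$, we have $\E\phi\ge\kappa\delta$, a bound independent of $w$.

Apply Theorem \ref{transfer} with $c=(-1)^{e-1}TW^{e-1}$, and fix $w$ so that the sum there is positive for all large $m$. A nonzero term provides $s$, $n$ and $x$ such that $\P$ contains $P=b+Wn$ and all the polynomials
$$P+Wcs^e\,\Nm(x+v)=P+(-1)^{e-1}T\,\Nm(Ws(x+v)).$$
So we may take $S=\{Ws:0\ne s\in\A_M\}$.
\end{proof}

Section \ref{S3} proves Theorem \ref{lift}, and Section \ref{S4} proves Theorem \ref{explicit}. Sections \ref{S5} to \ref{S8} prove Theorem \ref{transfer}. They adapt the argument of Tao and Ziegler \cite{tz1}, \cite{tz2} to characteristic $p$ and to our pattern. Section \ref{S9} proves Theorem \ref{gy}.

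\section{Projective polynomials}\label{S3}

The $\alpha^\flat$ are the projective polynomials of Abhyankar \cite{abh}. Theorem \ref{lift} is a variant of the theorem of Ore, Gleason and Marsh (see \cite{zierler}). The relation between such polynomials and the arithmetic of $D$ is well known; see \cite{ms}, \cite{kw}. We include short proofs of what we need.

\begin{proof}[Proof of Theorem \ref{lift}]
Since $\alpha_0\ne0$, the group $\ker\alpha$ has $p^m$ elements. It is stable under $\tau^e$, the Frobenius over $\F_{p^e}$. Letting $T$ act as $\tau^e$ makes it a vector space over the field $\A/F$, necessarily of dimension $1$. As $F$ is a Singer polynomial, Frobenius permutes $(\ker\alpha\setminus\{0\})/\F_p^\times$ transitively. The map $Y\mapsto Y^{p-1}$ sends this set injectively to roots of $\alpha^\flat$, and the size of the set is $\deg\alpha^\flat$. So the roots of $\alpha^\flat$ are distinct and form one Frobenius orbit.
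\end{proof}

\begin{lemma}\label{norm}
If $\alpha=y(\tau^e)+z(\tau^e)\tau$ and $F$ is given by \eqref{nrd}, then $F(\tau^e)$ annihilates $\ker\alpha$.
\end{lemma}

\begin{proof}
Let the commutative ring $\B$ act on $\overline{\F}_p$, with $T$ acting as $\tau^e$. If $\alpha Y=0$, then applying $\tau^i$ gives $(\sigma^iy)\cdot\tau^iY=-(\sigma^iz)\cdot\tau^{i+1}Y$. Using this for $i=0,\dots,e-1$ in turn, we get $\Nm(y)\cdot Y=(-1)^e\Nm(z)\cdot\tau^eY$.
\end{proof}

\begin{lemma}\label{singer}
Let $\ell$ tend to infinity through the primes. The proportion of Singer polynomials among the monic irreducible polynomials of degree $\ell$ tends to $1$. For $m=e\ell$, there are $\gg p^m/m$ Singer polynomials of degree $m$.
\end{lemma}

\begin{proof}
Fix an integer $a\ge2$. A prime $r$ dividing $a^\ell-1$ but not $a-1$ is congruent to $1$ modulo $\ell$. So there are at most $\ell\log a/\log\ell$ such primes, and the sum of their reciprocals is at most $\log a/\log\ell$.

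Take $a=p$. For $\ell>p$, the integer $(p^\ell-1)/(p-1)$ is coprime to $p-1$. Hence the proportion of elements of $\F_{p^\ell}^\times$ that fail to generate $\F_{p^\ell}^\times/\F_p^\times$ tends to $0$, which gives the first claim. Taking $a=p^e$ shows that $\F_{p^m}^\times$ has $\gg p^m$ generators. Their minimal polynomials are Singer polynomials.
\end{proof}

\section{Prime fields}\label{S4}

We now prove Theorem \ref{explicit}. Take $e=p$, and choose $\theta\in\F_{p^p}$ with $\theta^p=\theta+1$. On Laurent series in $1/T$ over $\overline{\F}_p$ define
$$C\Big(\sum_jc_jT^j\Big)=\sum_jc_{pj}T^j.$$
Since $h^p=h(T^p)$, we have $C(h^pr)=h\,C(r)$ for every series $r$. For $a\in\A$ put
$$\Gamma(a)=a-C(ah^{p-1})=h\cdot(1-C)(a/h).$$
The map $\Gamma:\A\to\A$ is linear. It is a version of the operator in Niederreiter's factoring algorithm \cite{nied}, and its kernel reflects the invariance of logarithmic derivatives under the Cartier operator. Note that
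\begin{equation}\label{deg}
\deg C(ah^{p-1})\le\frac{\deg a+(p-1)\deg h}{p}.
\end{equation}

\begin{lemma}\label{jac}
Let $a\in\A$, $\alpha=a(\tau)+\theta h(\tau)$ and $F=h+\Gamma(a)$. Then $F(\tau^p)\in D\alpha$. In particular $F(\tau^p)$ annihilates $\ker\alpha$.
\end{lemma}

\begin{proof}
We work in the division ring of fractions of $D$, and write $\mathsf h=h(\tau)$. From $\tau\theta-\theta\tau=\tau$ we get $b\theta-\theta b=\partial b$ for all $b\in\F_p(\tau)$, where $\partial=\tau\,d/d\tau$.

Jacobson's formula \cite[Chapter V, \S7]{jacobson} says that in a ring of characteristic $p$,
$$(\theta+b)^p=\theta^p+b^p+(\operatorname{ad}\theta)^{p-1}b$$
whenever the elements $(\operatorname{ad}\theta)^jb$, $j\ge0$, commute with each other. So $\beta=\theta+b$ satisfies
$$\beta^p-\beta=1+b^p-(1-\partial^{p-1})b.$$
The operator $1-\partial^{p-1}$ is linear over $\F_p(\tau^p)$. It fixes $\tau^j$ if $p\mid j$ and kills $\tau^j$ otherwise. Take $b=a(\tau)/\mathsf h=(ah^{p-1})(\tau)/h(\tau^p)$. Then $\beta\mathsf h=\alpha$, and the last identity becomes
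$$\mathsf h^p(\beta^p-\beta)=F(\tau^p).$$
This element is central, so conjugating by $\mathsf h$ gives
$$F(\tau^p)=(\mathsf h^{p-1}\beta^{p-1}-\mathsf h^{p-1})\,\alpha.$$
Finally, $\mathsf h^{p-1}\beta^{p-1}$ is the product, for $j=p-1,\dots,1$, of the elements $\mathsf h^j\beta\mathsf h^{1-j}=\alpha+j\,\partial\mathsf h$. These all lie in $D$.
\end{proof}

\begin{lemma}\label{cartier}
We have $\Gamma(V)=0$, and $h+\Gamma(\A)$ contains a reduced residue class modulo $Th$.
\end{lemma}

\begin{proof}
For a root $\rho$ of $h$ let $E_\rho=T/(T-\rho)=\sum_{j\ge0}\rho^jT^{-j}$. Then $C(E_\rho)=E_{\rho^p}$. Hence $C$ fixes $T\pi_i'/\pi_i=\sum_{\pi_i(\rho)=0}E_\rho$, which proves the first claim.

Next, $a_0=h\sum_\rho\rho^pE_\rho$ lies in $\A$, and
$$\Gamma(a_0)=h\sum_\rho(\rho^p-\rho)E_\rho.$$
This polynomial vanishes at $0$. It vanishes at no root of $h$, since these roots are simple and lie outside $\F_p$. So $h+\Gamma(a_0)$ is coprime to $Th$.

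Finally, if $r\in T\A$ then $C^jr=0$ for large $j$, and $\Gamma(h\sum_{j\ge0}C^jr)=hr$. So $\Gamma(\A)$ contains $Th\A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
The functions $T\pi_i'/\pi_i$ have disjoint nonempty sets of poles, so $\dim V=k$. The map $u\mapsto(u^\flat)^p-H^{p-1}u^\flat$ is linear, with kernel $\F_ph$. This kernel meets $V$ trivially, since $V\subset T\A$ and $h(0)\ne0$. Thus $\dim U=k$.

Let $m$ be a large prime. By Dirichlet's theorem in $\A$ \cite[Theorem 4.8]{rosen}, the class in Lemma \ref{cartier} contains $\gg_h p^m/m$ monic irreducible polynomials of degree $m$. By Lemma \ref{singer}, one of them is a Singer polynomial, say $F=h+\Gamma(a)$. By \eqref{deg}, $a$ is monic of degree $m$.

Let $u\in V$ and $z=(a+u)^\flat$. Then $h+\Gamma(a+u)$ is the same polynomial $F$. The operator $(a+u)(\tau)+\theta h(\tau)$ is monic of degree $m$, and its constant term is nonzero because $\theta h(0)\notin\F_p$. By Lemma \ref{jac} and Theorem \ref{lift}, $z+\theta H$ is irreducible over $\F_{p^p}$. Its $p$ conjugates are monic and distinct, so their product
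$$\prod_{j\in\F_p}(z+\theta H+jH)=z^p-H^{p-1}z+H^p$$
is monic and irreducible over $\F_p$. As $u$ runs over $V$, this product runs over the stated coset.
\end{proof}

\section{The polynomial Szemer\'edi theorem in function fields}\label{S5}

From now on $K=|\B_k|\ge4$. We use the following case of the theorem of Bergelson, Leibman and McCutcheon \cite{blm}. Here $\mathbf e_1,\dots,\mathbf e_K$ is the standard basis of $\A^K$.

\begin{theorem}[Bergelson-Leibman-McCutcheon]\label{blm}
Every subset of $\A^K$ of positive upper Banach density contains a configuration $\{\mathbf u,\mathbf u+s^e\mathbf e_1,\dots,\mathbf u+s^e\mathbf e_K\}$ with $0\ne s\in\A$.
\end{theorem}

The usual compactness and averaging arguments bound the size of $s$.

\begin{proposition}\label{sz}
For every $\delta>0$ there are $M\ge1$ and $\gamma>0$ with the following property. If $\psi:\G\to[0,1]$ has $\E\psi\ge\delta$, and $r_1,\dots,r_K\in\A$ satisfy $r_i\A_{eM}\subset\G$, then
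$$\sum_{0\ne s\in\A_M}\E_n\ \psi(n)\prod_{i=1}^K\psi(n+s^er_i)\ge2\gamma.$$
\end{proposition}

\begin{proof}
There is an $M$ such that every subset of $\A_M^K$ of density at least $\delta/4$ contains a configuration as in Theorem \ref{blm}. Otherwise, take a counterexample $E_M$ for each $M$, and form the union of the sets $E_M+T^M(1,\dots,1)$. This union has positive upper Banach density. Two of its points that share a coordinate lie in the same piece, so it contains no configuration. This contradicts Theorem \ref{blm}.

The set $E=\{n:\psi(n)\ge\delta/2\}$ has density at least $\delta/2$. Hence, for a proportion at least $\delta/4$ of $n\in\G$, the set $\{\mathbf u\in\A_M^K:n+\sum u_ir_i\in E\}$ has density at least $\delta/4$, and so contains a configuration. One base point $\mathbf u$ serves for a proportion at least $p^{-MK}\delta/4$ of all $n$. After translating $n$ by $\sum u_ir_i$, we see that the sum is at least $p^{-MK}(\delta/4)(\delta/2)^{K+1}$.
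\end{proof}

\section{Pseudorandom measures}\label{S6}

A measure is a family of functions $\nu:\G\to[0,\infty)$, indexed by $w$ and $m$.

\begin{definition}
A measure $\nu$ is \emph{$J$-pseudorandom} if it satisfies the following \emph{polynomial forms condition}. Let $R_1,\dots,R_j\in\A[y_1,\dots,y_r]$, with $j\le J$, be distinct polynomials independent of $w$ and $m$. Then
$$\E_n\,\E_{y\in Y}\prod_{i=1}^j\nu(n+cR_i(y))=1+o(1),$$
uniformly over smooth $c$ and over boxes $Y=\A_{m_1}\times\dots\times\A_{m_r}$, $\eta\le m_i\le m$, on which the $cR_i$ take values in $\G$.
\end{definition}

Only the number of polynomials is restricted. Their degrees and the number of variables affect just the rate of decay in $o(1)$. Expanding the product shows that if $\nu$ is $J$-pseudorandom, then so is $(\nu+1)/2$.

\section{Gowers norms}\label{S7}

A \emph{type} of order $d$ is a tuple $L=(L_1,\dots,L_d)$ of nonzero polynomials $L_i(h,z)$ in $h\in\B^r$ and $z\in\B$, each a linear form in the coordinates of $z$. Types are independent of $w$ and $m$. For smooth $c$ and real functions $\phi_\omega$ on $\G$, indexed by $\omega\in\{0,1\}^d$, put
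$$\langle(\phi_\omega)\rangle_{L,c}=\E_n\,\E_{h\in\B_\eta^r}\,\E_{z_1,\dots,z_d\in\B_\lambda}\prod_\omega\phi_\omega\Big(n+c\sum_i\omega_iL_i(h,z_i)\Big).$$
Let $\|\phi\|_{L,c}$ be the $2^d$-th root of this quantity when every $\phi_\omega$ equals $\phi$.

For fixed $h$, the element $cL_i(h,z_i)$ is uniformly distributed on a subgroup of $\G$, and the inner average is the usual box inner product along these subgroups. The Gowers-Cauchy-Schwarz inequality \cite[Appendix B]{gt-lin}, followed by H\"older's inequality in $h$, gives
\begin{equation}\label{gcs}
|\langle(\phi_\omega)\rangle_{L,c}|\le\prod_\omega\|\phi_\omega\|_{L,c}.
\end{equation}
Let $L\oplus L'$ be the concatenation of two types, with separate variables $h$. Taking some of the functions in \eqref{gcs} to be $1$ shows that $\|\phi\|_{L,c}\le\|\phi\|_{L\oplus L',c}$. The polynomials $\sum\omega_iL_i(h,z_i)$ are distinct, so if $\nu$ is $2^d$-pseudorandom then
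\begin{equation}\label{nu}
\|\nu-1\|_{L,c}=o(1),\qquad\|\nu\|_{L,c}=1+o(1).
\end{equation}

Let $\mathcal N$ be the set of the $K+1$ polynomials $0$ and $\Nm(x+v)$, $v\in\B_k$.

\begin{proposition}[Generalized von Neumann]\label{gvn}
There are a type $L$, an integer $J$ and $\kappa_1>0$, depending only on $p,e,k$, with the following property. If $\nu$ is $J$-pseudorandom, $c$ is smooth and $|\phi_R|\le\nu$ for all $R\in\mathcal N$, then
$$\Big|\E_n\,\E_{x\in\B_\lambda}\prod_{R\in\mathcal N}\phi_R(n+cR(x))\Big|\le\min_R\|\phi_R\|_{L,c}^{\kappa_1}+o(1).$$
\end{proposition}

\begin{proof}
We use Bergelson's PET induction, with weights as in \cite{tz1}. Since types can be concatenated, it is enough to bound the average in terms of one function $\phi_*=\phi_{R_*}$.

\emph{Systems.} A system is a finite set of distinct polynomials $R(x,y)$, called nodes. Here $x$ ranges over $\B_\lambda$, and $y$ is a tuple of variables, each ranging over $\B_\eta$ or $\B_\lambda$. Each node is active or inactive, and carries a function $\phi_R$ with $|\phi_R|\le\nu$. Inactive nodes carry $\nu$ itself. The value of the system is
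$$I=\E_{n,x,y}\prod_R\phi_R(n+cR(x,y)).$$
All our nodes have total degree at most $e$, so the arguments lie in $\G$. Adding one such polynomial to every node leaves $I$ unchanged. We start from $\mathcal N$, with all nodes active.

\emph{Differencing.} Choose a node $R_0$ and a range $Z\in\{\B_\eta,\B_\lambda\}$. Subtract $R_0$ from every node, and let $\mathcal N_0$ be the set of nodes that are now independent of $x$. Replace $x$ by $x+z$, average over $z\in Z$, and apply Cauchy-Schwarz with the weight $\prod_{R\in\mathcal N_0}\nu(n+cR)$, whose mean is $1+o(1)$. We get $I^2\le(1+o(1))I'$, where
$$I'=\E_{n,x,y}\prod_{R\in\mathcal N_0}\nu(n+cR)\ \Big(\E_{z\in Z}\prod_{R\notin\mathcal N_0}\phi_R(n+cR(x+z,y))\Big)^2.$$
Since $Z$ is a subgroup of $\B_\lambda$, this is the value of a system with one more variable $z\in Z$. In it, the nodes of $\mathcal N_0$ are inactive, and every other node $R$ gives two nodes $R(x,y)$ and $R(x+z,y)$, with the same function and status as $R$. The nodes remain distinct, because each $R(x+z,y)$ involves $z$.

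\emph{Reduction to degree one.} Define the distance between two nodes as the degree in $x$ of their difference, taken to be $0$ if the difference does not involve $x$. This satisfies the ultrametric inequality.

The conjugates $\sigma^ix$ are obtained from the coordinates of $x$ by an invertible linear substitution over $\F_{p^e}$. Every node has degree at most $1$ in each conjugate, and differencing preserves this. So if a node $R$ has degree $j\ge1$ in $x$, then its leading form has a nonzero partial derivative, and
\begin{equation}\label{drop}
\deg_x\big(R(x+z,y)-R(x,y)\big)=j-1.
\end{equation}
This holds however small $p$ is.

We maintain the property that \emph{the active node $R_*$ is at distance at least $1$ from every other node}. It holds initially, since $\Nm(x+v)-\Nm(x+v')$ has degree $e-1\ge1$ for $v\ne v'$.

Let $\Delta$ be the diameter of the set of active nodes; initially $\Delta=e$. While $\Delta\ge2$, we difference with range $\B_\eta$ at an active node $R_0$ at distance $\Delta$ from $R_*$. The node $R_*(x,y)$ remains the distinguished one. It is at distance $\Delta-1\ge1$ from $R_*(x+z,y)$, by \eqref{drop}. It is at distance at least $1$ from every other new node $R(x+z,y)$, as one sees by putting $z=0$. So the property is preserved.

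We must choose the nodes $R_0$ so that the process stops. Let $w_j$ be the number of distinct leading forms of degree $j$ in $x$ among the $R-R_0$, with $R$ active. After differencing, the active nodes have positive degree and exactly these leading forms. In particular the diameter does not grow. If it drops, any new $R_0$ at maximal distance from $R_*$ will do. If not, take the new $R_0$ to be an active node of least degree $j$. When $j=\Delta$ the leading forms are not all equal, and we choose $R_0$ with a leading form different from that of $R_*$. In either case $R_0$ is at distance $\Delta$ from $R_*$. Subtracting it leaves $w_i$ unchanged for $i>j$ and lowers $w_j$ by $1$.

Thus $(\Delta,w_e,\dots,w_1)$ decreases lexicographically, and the process stops. It stops with $\Delta=1$, since both copies of $R_*$ are active.

\emph{The linear case.} Let $h\in\B_\eta^r$ denote the variables introduced so far, and translate so that $R_*=0$. All other nodes now involve $x$. Each active one is the sum of a polynomial in $h$ and a nonzero linear form in $x$. Let $L_1(h,x),\dots,L_d(h,x)$ be the distinct forms that occur. They make up our type $L$.

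For $i=1,\dots,d$, difference at an active node $R_0$ with linear part $L_i$, using a new variable $z_i\in\B_\lambda$, and then add $R_0$ back to every node. This deactivates the nodes at distance $0$ from $R_0$. It replaces every other node $R(x)$ by the pair $R(x)$ and $R(x+z_i)-L_i(h,z_i)$.

After these $d$ steps, the active nodes are the $-\sum\omega_iL_i(h,z_i)$, all carrying $\phi_*$, and every inactive node involves $x$. Put $n_\omega=n-c\sum\omega_iL_i(h,z_i)$. The final value is
$$I_{\mathrm{fin}}=\E_{n,h,z}\ \Omega\prod_\omega\phi_*(n_\omega),\qquad\text{where}\quad\Omega=\E_x\prod_{R\text{ inactive}}\nu(n+cR).$$
By Cauchy-Schwarz,
$$\Big|I_{\mathrm{fin}}-\|\phi_*\|_{L,c}^{2^d}\Big|^2\le\Big(\E\prod_\omega\nu(n_\omega)\Big)\Big(\E\,(\Omega-1)^2\prod_\omega\nu(n_\omega)\Big).$$
Expand $\Omega^2$ using two independent copies of $x$. The polynomials in each resulting product are distinct, since the inactive nodes involve $x$. So the right side is $o(1)$ by the polynomial forms condition.

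Hence, if there were $N$ differencing steps in all, the initial value satisfies $|I|^{2^N}\le\|\phi_*\|_{L,c}^{2^d}+o(1)$. The steps depend only on $\mathcal N$ and $R_*$, and so does the number of forms used.
\end{proof}

\section{A decomposition and a transference principle}\label{S8}

Fix the type $L$ of Proposition \ref{gvn}, of order $d$, and increase $J$ so that $J\ge4^d$. Throughout this section $\nu$ is $J$-pseudorandom. A \emph{$c$-dual function} is a function
$$\D(n)=\E_{h,z}\prod_{\omega\ne0}u_\omega\Big(n+c\sum_i\omega_iL_i(h,z_i)\Big),\qquad u_\omega:\G\to[-1,1].$$
It matters that the next lemma holds for every $j$, with no increase in $J$.

\begin{lemma}\label{dual}
Fix $j\ge0$. If $c_1,\dots,c_j$ are smooth and each $\D_l$ is a $c_l$-dual function, then $\E(\nu-1)\D_1\cdots\D_j=o(1)$, uniformly in the $\D_l$.
\end{lemma}

\begin{proof}
For each $i$ pick a nonzero coefficient $a_i(h)$ of the linear form $L_i(h,\cdot)$. Let $h^{(l)}$ be the variable $h$ in the definition of $\D_l$. Put $a=\prod_{i,l}a_i(h^{(l)})$ and $c=c_1\cdots c_j$.

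Fix the $h^{(l)}$. Since $\eta/\lambda\to0$, the subgroup $ca\A_\eta$ lies in $c_la_i(h^{(l)})\A_\lambda$, and hence in $c_lL_i(h^{(l)},\B_\lambda)$, for all $i$ and $l$. So in every $\D_l$ we may add $cay_i$ to the $i$-th shift without changing the average. Do this with the same $y_1,\dots,y_d\in\A_\eta$ for all $l$, and average over the $y_i$. For fixed values of the original shifts, we are left with
$$\E_{n,y}\ (\nu-1)(n)\prod_{\omega\ne0}U_\omega\Big(n+ca\sum_i\omega_iy_i\Big),\qquad|U_\omega|\le1.$$
The Gowers-Cauchy-Schwarz inequality, and H\"older's inequality in the $h^{(l)}$, now give
$$|\E(\nu-1)\D_1\cdots\D_j|^{2^d}\le\E_{h^{(1)},\dots,h^{(j)}}\,\E_{n,y}\prod_\omega(\nu-1)\Big(n+ca\sum_i\omega_iy_i\Big).$$
The $2^d$ polynomials $a\sum\omega_iy_i$ are distinct and $c$ is smooth, so this is $o(1)$.
\end{proof}

The next lemma is the densification argument of Conlon, Fox and Zhao \cite{cfz}, as used in \cite{tz2}.

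\begin{lemma}\label{dens}
Let $0<\epsilon\le1$ and $|\phi|\le\nu$. If $|\E\phi\D|\le\epsilon$ for every $c$-dual function $\D$, then $\|\phi\|_{L,c}\le\epsilon^{\kappa_2}+o(1)$, where $\kappa_2>0$ depends only on $d$.
\end{lemma}

\begin{proof}
We show by induction on $j$ that
\begin{equation}\label{ind}
|\langle(\phi_\omega)\rangle_{L,c}|\le\epsilon^{2^{-j}}+o(1)
\end{equation}
whenever $\phi_0=\phi$, some $j$ of the other functions are bounded in absolute value by $\nu$, and the rest by $1$. The case $j=0$ is the hypothesis, and the case $j=2^d-1$ gives the lemma.

Let $\omega'\ne0$ be one of the $j$ indices. Write the inner product as $\E\phi_{\omega'}\Psi$, where
$$\Psi(n)=\E_{h,z}\prod_{\omega\ne\omega'}\phi_\omega\Big(n+c\sum_i(\omega_i-\omega_i')L_i(h,z_i)\Big).$$
Define $\Psi^+$ in the same way, with each $\phi_\omega$ replaced by its bound $\nu$ or $1$. Then $|\Psi|\le\Psi^+$, and $\E(\Psi^+-1)^2=o(1)$ by the polynomial forms condition.

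After changing the signs of some $z_i$, the average $\E(\nu-1)\Psi^2$ is an inner product of type $L\oplus L$. One of its entries is $\nu-1$, and the others are bounded by $\nu$ or $1$. So it is $o(1)$, by \eqref{gcs} and \eqref{nu}. Hence
$$(\E\phi_{\omega'}\Psi)^2\le(\E\nu)(\E\nu\Psi^2)=\E\Psi^2+o(1).$$
Let $\Psi'$ be the truncation of $\Psi$ to $[-1,1]$. Since $|\Psi-\Psi'|\le|\Psi^+-1|$, we have $\E\Psi^2=\E\Psi'\Psi+o(1)$. But $\E\Psi'\Psi$ is the original inner product with $\phi_{\omega'}$ replaced by the bounded function $\Psi'$. The induction hypothesis applies to it, and \eqref{ind} follows.
\end{proof}

We quote the dense model theorem of Green, Tao and Ziegler in the form due to Reingold, Trevisan, Tulsiani and Vadhan \cite{rttv}, as stated in \cite{tz2}; see also Gowers \cite{gowers}.

\begin{theorem}[Dense model theorem]\label{dmt}
For every $\epsilon>0$ there are $j_0$ and $\epsilon'>0$ with the following property. Let $\mathcal F$ be a family of functions from a finite set to $[-1,1]$. Let $\nu\ge0$ satisfy $|\E(\nu-1)\D_1\cdots\D_j|\le\epsilon'$ for all $0\le j\le j_0$ and $\D_1,\dots,\D_j\in\mathcal F$. Then for every $0\le\phi\le\nu$ there is $0\le\psi\le1$ such that $|\E(\phi-\psi)\D|\le\epsilon$ for all $\D\in\mathcal F$.
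\end{theorem}

\begin{proof}[Proof of Theorem \ref{transfer}]
Take $M$ and $\gamma$ from Proposition \ref{sz}, applied with $\delta/2$. We may assume $w\ge M$, so that $cs^e$ is smooth for all $0\ne s\in\A_M$. Let $\mathcal F$ consist of the $cs^e$-dual functions for all these $s$. It contains the constant function $1$.

Fix a small $\epsilon\le\delta/2$. By Lemma \ref{dual}, Theorem \ref{dmt} applies once $w$, and then $m$, is large enough. The resulting $\psi$ has $\E\psi\ge\delta/2$. Apply Proposition \ref{sz} with the $r_i$ equal to the $c\,\Nm(x+v)$, and average over $x$. This gives
$$\sum_{0\ne s\in\A_M}\Lambda_{cs^e}(\psi)\ge2\gamma.$$

The functions $\phi/2$, $\psi/2$ and $(\phi-\psi)/2$ are bounded in absolute value by the $J$-pseudorandom measure $(\nu+1)/2$. Lemma \ref{dens} gives $\|\phi-\psi\|_{L,cs^e}\ll\epsilon^{\kappa_2}+o(1)$. Replacing $\phi$ by $\psi$ in one position at a time and using Proposition \ref{gvn}, we obtain
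$$|\Lambda_{cs^e}(\phi)-\Lambda_{cs^e}(\psi)|\ll\epsilon^{\kappa_1\kappa_2}+o(1),$$
with an implied constant depending only on $K$. There are fewer than $p^M$ values of $s$. So the theorem follows if $\epsilon$ is small enough in terms of $M$ and $\gamma$.
\end{proof}

\section{The polynomial forms condition}\label{S9}

It remains to prove Theorem \ref{gy}. We use the smoothed Goldston-Y{\i}ld{\i}r{\i}m divisor sum, as in \cite{tz1} and \cite{le}. Fix a smooth function $\chi:\R\to\R$ supported on $[-1,1]$, with $\chi(0)>0$ and $\int_0^\infty(\chi')^2=1$. Let $R=m/(4J)$ and
$$\nu(n)=R\,\frac{\Phi(W)}{|W|}\Bigg(\sum_{\substack{d\mid b+Wn\\ d\text{ monic}}}\mu(d)\chi\Big(\frac{\deg d}R\Big)\Bigg)^2.$$
If $b+Wn$ is irreducible then only $d=1$ contributes, so $\nu(n)$ has the required value with $\kappa=\chi(0)^2/(4J)$. A polynomial of degree $m$ has $p^{O(m/\log m)}$ divisors \cite{le}, so
\begin{equation}\label{sup}
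\max\nu\le p^{O(m/\log m)}.
\end{equation}

\begin{proposition}[Goldston-Y{\i}ld{\i}r{\i}m estimate]\label{corr}
Let $r_1,\dots,r_j\in\G$ be distinct, with $j\le J$, and put $\Delta=\prod_{l<l'}(r_l-r_{l'})$. Then, uniformly in $b$ and the $r_l$,
$$\E_n\prod_{l=1}^j\nu(n+r_l)=1+o(1)+O(\Sigma),\qquad\Sigma=\sum_{\substack{\pi\mid\Delta\\ \deg\pi>w}}\frac{(\deg\pi)^{C_0}}{|\pi|},$$
where $C_0$ depends only on $J$.
\end{proposition}

\begin{proof}
Expand the squares. In each nonzero term, the least common multiple of the $2j$ divisors has degree at most $2JR=m/2$. So $n$ is uniformly distributed modulo it, and the probability of the divisibility conditions factors over the $\pi$.

Write $\chi(u)=\int_\R\rho(\xi)\exp(-(1+i\xi)u)\,d\xi$, with $\rho$ rapidly decreasing. Put
$$z_l=\frac{1+i\xi_l}R,\quad z_l'=\frac{1+i\xi_l'}R,\quad a_l=\exp(-z_l\deg\pi),\quad a_l'=\exp(-z_l'\deg\pi).$$
Since $b$ is coprime to $W$, the average equals
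$$\Big(R\,\frac{\Phi(W)}{|W|}\Big)^j\int_{\R^{2j}}\prod_{\deg\pi>w}E_\pi\ \prod_l\rho(\xi_l)\rho(\xi_l')\,d\xi_l\,d\xi_l',$$
where
$$E_\pi=\E_{n\bmod\pi}\prod_l\Big(1-(a_l+a_l'-a_la_l')\,1_{\pi\mid b+W(n+r_l)}\Big).$$
Everything converges absolutely, as $\Re z_l=\Re z_l'=1/R>0$. Compare $E_\pi$ with
$$E_\pi'=\prod_l\frac{(1-a_l/|\pi|)(1-a_l'/|\pi|)}{1-a_la_l'/|\pi|}.$$
For $\deg\pi>w$, each of the $j$ events in $E_\pi$ has probability $1/|\pi|$, so $|E_\pi/E_\pi'-1|\le C_0/|\pi|$. If $\pi\nmid\Delta$ the events are disjoint, and $E_\pi/E_\pi'=1+O(|\pi|^{-2})$.

Order the $\pi\mid\Delta$ by degree and telescope, using $\sum_{\deg\pi\le u}1/|\pi|\le1+\log u$. This shows that $\prod_{\pi\mid\Delta,\ \deg\pi>w}(1+C_0/|\pi|)=1+O(\Sigma)$. Therefore, uniformly in $\xi$ and $\xi'$,
\begin{equation}\label{ratio}
\prod_{\deg\pi>w}E_\pi/E_\pi'=1+O(p^{-w}+\Sigma).
\end{equation}

The zeta function of $\A$ gives $\prod_\pi(1-\exp(-z\deg\pi)/|\pi|)=1-\exp(-z)$ for $\Re z>0$. So $\Theta=(R\,\Phi(W)/|W|)^j\prod_{\deg\pi>w}E_\pi'$ satisfies
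$$\Theta=\prod_l\frac{R(1-\exp(-z_l))(1-\exp(-z_l'))}{1-\exp(-z_l-z_l')}\prod_{\deg\pi\le w}\frac{(1-1/|\pi|)^j}{E_\pi'}.$$
We have $|1-\exp(-z_l-z_l')|\gg1/R$, and hence $\Theta\ll_w\prod_l(1+|\xi_l|)(1+|\xi_l'|)$. As $m\to\infty$ with $w$ fixed, $\Theta$ tends pointwise to
$$\prod_l\frac{(1+i\xi_l)(1+i\xi_l')}{2+i\xi_l+i\xi_l'}.$$
By dominated convergence, the integral of $\Theta\prod\rho(\xi_l)\rho(\xi_l')$ tends to $(\int_0^\infty(\chi')^2)^j=1$. The integral of its absolute value tends to a constant independent of $w$. Together with \eqref{ratio}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gy}]
Let $R_1,\dots,R_j$, $c$ and $Y$ be as in the polynomial forms condition. The polynomial $\Delta(y)=\prod_{l<l'}(R_l(y)-R_{l'}(y))$ is nonzero and independent of $w$ and $m$. So for large $w$ it remains nonzero modulo every $\pi$ of degree greater than $w$. No such $\pi$ divides $c$.

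Each coordinate of $y\in Y$ takes a given value with probability at most $p^{-\eta}$. It lies in a given class modulo $\pi$ with probability at most $\max(|\pi|^{-1},p^{-\eta})$. By the Schwartz-Zippel lemma, $\Delta(y)=0$ with probability $O(p^{-\eta})$, and each such $\pi$ divides $\Delta(y)$ with probability $O(|\pi|^{-1}+p^{-\eta})$.

By \eqref{sup} and the choice of $\eta$, the $y$ with $\Delta(y)=0$ contribute $o(1)$. For the remaining $y$ we have $\deg\Delta(y)=O(m)$, and we apply Proposition \ref{corr} with $r_l=cR_l(y)$. There are at most $p^u$ polynomials $\pi$ of degree $u$, so the average of $\Sigma$ over these $y$ is
$$\ll\sum_{w<u\le O(m)}u^{C_0}(p^{-u}+p^{-\eta})=o(1).$$
Thus $\nu$ is $J$-pseudorandom. This completes the proof of Theorem \ref{gy}, and with it the proof of Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abh} S. S. Abhyankar, \emph{Projective polynomials}, Proc. Amer. Math. Soc. 125 (1997).

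\bibitem{blm} V. Bergelson, A. Leibman, R. McCutcheon, \emph{Polynomial Szemer\'edi theorems for countable modules over integral domains and finite fields}, J. Anal. Math. 95 (2005).

\bibitem{chlpt} A. Castillo, C. Hall, R. J. Lemke Oliver, P. Pollack, L. Thompson, \emph{Bounded gaps between primes in number fields and function fields}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem{cfz} D. Conlon, J. Fox, Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015).

\bibitem{gwx} H. Gou, V. Y. Wang, M. W. Xu, \emph{Landau's problems through ratios of $L$-functions}, arXiv:2611.18825.

\bibitem{gowers} W. T. Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn-Banach theorem}, Bull. London Math. Soc. 42 (2010).

\bibitem{gt} B. Green, T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008).

\bibitem{gt-lin} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

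\bibitem{hall} C. Hall, \emph{$L$-functions of twisted Legendre curves}, J. Number Theory 119 (2006).

\bibitem{jacobson} N. Jacobson, \emph{Lie algebras}, Interscience, 1962.

\bibitem{kw} S. Kuttner, Q. Wang, \emph{Irreducible projective polynomials}, arXiv:2611.18927.

\bibitem{le} T. H. L\^e, \emph{Green-Tao theorem in function fields}, Acta Arith. 147 (2011).

\bibitem{maynard} J. Maynard, \emph{Small gaps between primes}, Ann. of Math. 181 (2015).

\bibitem{ms} G. McGuire, J. Sheekey, \emph{A characterization of the number of roots of linearized and projective polynomials in the field of coefficients}, Finite Fields Appl. 57 (2019).

\bibitem{nied} H. Niederreiter, \emph{A new efficient factorization algorithm for polynomials over small finite fields}, Appl. Algebra Engrg. Comm. Comput. 4 (1993).

\bibitem{parshall} H. Parshall, \emph{Small gaps between configurations of prime polynomials}, J. Number Theory 162 (2016).

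\bibitem{pollack} P. Pollack, \emph{An explicit approach to Hypothesis H for polynomials over a finite field}, in: Anatomy of integers, CRM Proc. Lecture Notes 46, 2008.

\bibitem{rttv} O. Reingold, L. Trevisan, M. Tulsiani, S. Vadhan, \emph{New proofs of the Green-Tao-Ziegler dense model theorem: an exposition}, arXiv:0806.0381.

\bibitem{rosen} M. Rosen, \emph{Number theory in function fields}, Springer, 2002.

\bibitem{ss} W. Sawin, M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\mathbb F_q[T]$}, Ann. of Math. 196 (2022).

\bibitem{shao} X. Shao, \emph{Narrower arithmetic progressions in the primes}, arXiv:2611.23488.

\bibitem{tz1} T. Tao, T. Ziegler, \emph{The primes contain arbitrarily long polynomial progressions}, Acta Math. 201 (2008).

\bibitem{tz2} T. Tao, T. Ziegler, \emph{Narrow progressions in the primes}, in: Analytic number theory, Springer, 2015; arXiv:1409.1327.

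\bibitem{zhang} Y. Zhang, \emph{Bounded gaps between primes}, Ann. of Math. 179 (2014).

\bibitem{zierler} N. Zierler, \emph{On the theorem of Gleason and Marsh}, Proc. Amer. Math. Soc. 9 (1958).

\end{thebibliography}

\end{document}
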